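\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\title[The decomposition theorem for well partial orders]{The decomposition theorem\\ for well partial orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\set}[2]{\{\,{#1}\mid{#2}\,\}}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\om}{\omega}
\newcommand{\rst}{{\restriction}}

\begin{document}

\begin{abstract}
We prove the conjecture of Abraham, Bonnet and Kubi\'s that every well
partial order is a countable union of better partial orders. In fact a
well partial order of infinite cardinality $\kappa$ is a countable union
of sets, the $n$th of which has a quasi-embedding into the product of
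$n$ copies of $\kappa$, and so has maximal order type at most
$\kappa^n$. We determine exactly which pieces such decompositions
require, and classify the well partial orders of cardinality $\aleph_1$
up to countable decomposition.
\end{abstract}

\maketitle

\section{Introduction}

A sequence $(x_i)$ in a partial order is \emph{bad} if $x_i\nleq x_j$
whenever $i<j$, and a partial order without infinite bad sequences is a
\emph{wpo} (well partial order). The simplest wpo's are the ordinals
and, by Dickson's lemma, their finite products. This paper is about how
far an arbitrary wpo can be from these examples. There are two classical
ways of measuring the distance.

The first is due to Nash-Williams (\cite{NW65}). We give his definition
in the form it takes in \cite{Sim85}. Let $[\N]^\om$ be the space of
infinite subsets of $\N$, and write $X^-$ for $X\setminus\{\min X\}$.

\begin{definition}
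A partial order $P$ is a \emph{bpo} (better partial order) if for every
locally constant $f:[\N]^\om\to P$ there is an $X$ with
$f(X)\leq f(X^-)$.
\end{definition}

Every bpo is a wpo. Unlike wpo's, bpo's are preserved by the usual
infinitary constructions, a fact on which Laver's proof of
Fra\"\i ss\'e's conjecture (\cite{Laver}) depends. Rado (\cite{Rado})
found a countable wpo which is not a bpo. Since a finite union of bpo's
is a bpo, his example cannot be repaired by cutting it into finitely
many pieces. Abraham, Bonnet and Kubi\'s (\cite{ABK}) proposed that
countably many pieces always suffice.

\begin{conjecture}\label{ABK}
Every wpo is a countable union of bpo's.
\end{conjecture}

This is known as the ABK conjecture. Abraham, Bonnet, D\v zamonja and
Pouzet (\cite{ABDP}) showed that countable unions of bpo's are closed
under a number of operations, and in this way ruled out several
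potential counterexamples.\smallskip

The second measure comes from linear extensions. De Jongh and Parikh
(\cite{JP}) proved that among the linear extensions of a wpo $P$ there
is one of largest order type. This ordinal is the \emph{maximal order
type} $o(P)$. It is also the rank of the tree of finite bad sequences of
$P$ (\cite{KT}), and Marcone and Shore (\cite{MS}) used this tree to
determine the logical strength of the theorem. A wpo of infinite
cardinality $\kappa$ can have any maximal order type in
$[\kappa,\kappa^+)$. For linear wpo's, however, all this complexity
disappears after a countable partition. This is the paradox of Milner
and Rado (\cite{MR}).

\begin{theorem}\label{MR}
If $\kappa$ is an infinite cardinal, every ordinal below $\kappa^+$ is a
union $\bigcup_{n\geq1}A_n$ in which $A_n$ has order type at most
$\kappa^n$.
\end{theorem}

Our main result proves Conjecture \ref{ABK} and extends Theorem \ref{MR}
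to all wpo's. Write $\kappa^{\times n}$ for the set of $n$-tuples from
$\kappa$ with the coordinatewise order, reserving $\kappa^n$ for ordinal
exponentiation. A map $f$ between partial orders is a
\emph{quasi-embedding} if $f(y)\leq f(x)$ implies $y\leq x$, and an
\emph{embedding} if the converse holds as well.

\begin{theorem}\label{main}
Let $\kappa$ be an infinite cardinal and $P$ a wpo of cardinality at
most $\kappa$. Then $P$ has a partition into sets $P_n$, $n\geq1$, some
possibly empty, such that for every $n$:
\begin{enumerate}
  \item $P_n$ has a quasi-embedding into $\kappa^{\times n}$;
  \item $P_n$ is a bpo;
  \item $o(P_n)\leq\kappa^n$.
\end{enumerate}
\end{theorem}

One may then ask for the best theorem of this kind. Let $[\lambda]^k$ be
the set of strictly increasing $k$-tuples from the ordinal $\lambda$.
The \emph{pattern} of a pair $(s,t)$ of tuples records, for all $i$ and
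$j$, whether $s_i<t_j$, $s_i=t_j$ or $s_i>t_j$. An \emph{indiscernible
order} is a partial order on some $[\lambda]^k$, with $\lambda$
infinite, which contains the coordinatewise order and in which the truth
of $s\leq t$ depends only on the pattern of $(s,t)$. For given $\lambda$
and $k$ there are finitely many of these. A class of partial orders is
\emph{hereditary} if it contains every partial order which embeds into
one of its members.

\begin{theorem}\label{optimal}
For a hereditary class $\CC$, the following are equivalent:
\begin{enumerate}
  \item every wpo is a countable union of members of $\CC$;
  \item $\CC$ contains all indiscernible orders.
\end{enumerate}
\end{theorem}

We also answer the corresponding question for a single wpo of successor
cardinality. The \emph{$\mu^+$-basic orders}, to be defined in Section
\ref{sect:basic}, are wpo's on certain subsets of $[\mu^+]^k$ whose
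order again depends only on patterns. Up to mutual embeddability there
are countably many of them.

\begin{theorem}\label{basic}
Let $\mu$ be an infinite cardinal, $P$ a wpo of cardinality at most
$\mu^+$, and $\CC$ a hereditary class. The following are equivalent:
\begin{enumerate}
  \item $P$ is a union of at most $\mu$ members of $\CC$;
  \item every $\mu^+$-basic order which embeds into $P$ belongs to $\CC$.
\end{enumerate}
\end{theorem}

Thus a subset of a fixed countable list is a complete invariant for
wpo's of cardinality $\aleph_1$ up to countable decomposition (Corollary
\ref{invariant}).\smallskip

These theorems are related to the infinite forms of Dilworth's theorem.
Perles (\cite{Perles}) observed that $\om_1\times\om_1$ is not a
countable union of chains. Abraham (\cite{Abr}) proved that a partial
order without infinite antichains is a countable union of chains unless
it contains $[\om_1]^2$, ordered coordinatewise, or its dual. See
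\cite{AP} for larger numbers of chains. Those results concern the single
class of chains, but need no bound on the size of the order. Theorem
\ref{basic} applies to every hereditary class, but does need such a
bound. Products of ordinals also appear in a theorem of Pouzet and of
Milner and Prikry (\cite{MP}), according to which every directed wpo has
a cofinal subset which is a finite product of ordinals. Theorem
\ref{main} accounts for all the elements of the wpo.

Our proof combines two devices which have been used separately before.
One is to pass from a wpo to its ideals, and to iterate. Ideals were
used in the study of bpo's by Carroy and Pequignot (\cite{CP}), and
iterated ideals by Pakhomov and Sold\`a (\cite{PS}). The other is to
attach to each point a finite descending sequence of ordinals by means
of a chain of elementary submodels. This is in the tradition of Davies
(\cite{Davies}); see \cite{SS} for a survey. What brings them together
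is that an elementary submodel assigns to each point of a wpo a
\emph{countably} directed ideal. The ideals of a wpo need not form a
wpo, as Rado's example shows, but the countably directed ones
do.\smallskip

Conjecture \ref{ABK} is usually stated for quasi orders. The two forms
are equivalent, since a decomposition of the quotient partial order
lifts to the quasi order. We work in ZFC throughout.\smallskip

The paper is arranged as follows. Section \ref{sect:ideals} relates
initial segments to elementary submodels. Section \ref{sect:main} proves
Theorem \ref{main}, Section \ref{sect:indisc} proves Theorem
\ref{optimal}, and Section \ref{sect:basic} proves Theorem \ref{basic}.
In Section \ref{sect:FAC} we combine Theorem \ref{main} with a theorem
from \cite{ABCDT} to decompose every partial order without infinite
antichains.

\section{Initial segments of wpo's in elementary
submodels}\label{sect:ideals}

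We use the same letter for a partial order and its domain, and subsets
carry the induced order. An \emph{initial segment} is a downward closed
subset. Recall that in a wpo there is no infinite strictly decreasing
sequence of initial segments, and that the complement of an initial
segment is the upward closure of a finite set. Note also that
quasi-embeddings are one-to-one and send bad sequences to bad sequences.

The following standard Lemma reduces Theorem \ref{main} to its first
clause.

\begin{lemma}\label{dickson}
If $\kappa$ is an infinite cardinal and $P$ has a quasi-embedding into
$\kappa^{\times n}$, then $P$ is a bpo and $o(P)\leq\kappa^n$.
\end{lemma}
\begin{proof}
Let $g$ be the quasi-embedding, and suppose that $f:[\N]^\om\to P$ is
locally constant with $f(X)\nleq f(X^-)$ for all $X$. Color $X$ by the
least $i<n$ such that $g(f(X))_i>g(f(X^-))_i$. This coloring is locally
constant. By the clopen Ramsey theorem it has a constant value $i$ on
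the infinite subsets of some infinite $Y$. The $i$th coordinates of the
images of $Y,Y^-,Y^{--},\dots$ are then a descending sequence of
ordinals, which is impossible. So $P$ is a bpo.

Since $g$ maps the tree of bad sequences of $P$ into that of
$\kappa^{\times n}$, we have $o(P)\leq o(\kappa^{\times n})$. By
\cite{JP} the maximal order type of a product is the natural product of
the maximal order types of the factors. The natural product of $n$
copies of $\kappa$ is $\kappa^n$.
\end{proof}

\begin{definition}
A \emph{$\sigma$-ideal} of $P$ is an initial segment $I$ such that every
countable subset of $I$, including the empty one, has an upper bound in
$I$. We denote by $P'$ the set of $\sigma$-ideals of $P$, ordered by
inclusion. We let $P^{(0)}=P$ and $P^{(j+1)}=(P^{(j)})'$.
\end{definition}

\begin{lemma}\label{derived}
If $P$ is a wpo, so is $P'$. Hence every $P^{(j)}$ is a wpo.
\end{lemma}
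\begin{proof}
Suppose that $I_n\nsubseteq I_m$ for all $n<m$, and pick
$y_{n,m}\in I_n\setminus I_m$. Let $y_n\in I_n$ be an upper bound of
$\set{y_{n,m}}{m>n}$. For $n<m$ we have $y_n\notin I_m$ and
$y_m\in I_m$, so that $y_n\nleq y_m$. Thus $(y_n)$ is an infinite bad
sequence in $P$.
\end{proof}

Given $P$, we fix a regular cardinal $\theta$ so large that $H_\theta$
contains all the $P^{(j)}$ and their power sets. By a \emph{model} we
mean an elementary submodel of $(H_\theta,\in)$. A model which has $P$
as an element also has each $P^{(j)}$ as an element. Every countable
element of a model is a subset of it. More generally, if $\mu$ is an
infinite cardinal and $\mu+1\subseteq M$, then every element of the
model $M$ of cardinality at most $\mu$ is a subset of $M$.

\begin{lemma}\label{generic}
Let $M$ be a model, $Q\in M$ a wpo, and $x\in Q$. Among the initial
segments of $Q$ which belong to $M$ and contain $x$ there is a least
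one, which we denote by $I_M(x)$. Moreover:
\begin{enumerate}
  \item if $y\in I_M(x)\cap M$ then $y\leq x$;
  \item $I_M(x)$ is a $\sigma$-ideal;
  \item $I_M(x)$ has a maximum if and only if $x\in M$;
  \item if $I\in M$ is an initial segment and $x\in I$ is an upper bound
      of $I\cap M$, then $I=I_M(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The initial segments in question include $Q$, are closed under finite
intersections, and are well founded under inclusion. So there is a least
one. Call it $J$.

(1) If $y\in J\cap M$ then $\set{z\in J}{y\nleq z}$ is an initial
segment which belongs to $M$ and is properly contained in $J$. It
therefore omits $x$, which means that $y\leq x$.

(2) Otherwise, by elementarity, some countable $S\subseteq J$ without an
upper bound in $J$ belongs to $M$. Then $S\subseteq M$, and by (1)
$x\in J$ is an upper bound of $S$.

(3) If $x\in M$ then $J=\set{z}{z\leq x}$. Conversely, a maximum $y$ of
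$J$ belongs to $M$, and $x\leq y\leq x$ by (1).

(4) Certainly $J\subseteq I$. If $J\neq I$, by elementarity there is
$y\in(I\setminus J)\cap M$. But $y\leq x\in J$, so $y\in J$.
\end{proof}

\begin{definition}\label{filtration}
A \emph{filtration} for the wpo $P$ is an increasing sequence
$(M_\alpha)_{\alpha<\lambda}$ of models such that $P\in M_0$,
$P\subseteq\bigcup_\alpha M_\alpha$, and
$M_\alpha=\bigcup_{\beta<\alpha}M_\beta$ for limit $\alpha$. For
$z\in\bigcup_\alpha M_\alpha$ let $b(z)$ be the least $\alpha$ with
$z\in M_\alpha$. Thus $b(z)$ is either $0$ or a successor.

The \emph{derived sequence} $x^0,\dots,x^k$ of $x\in P$ is defined as
follows. Let $x^0=x$. If $b(x^j)=0$, stop. If $b(x^j)=\alpha+1$, let
$x^{j+1}=I_{M_\alpha}(x^j)$, computed in the wpo $P^{(j)}$.
\end{definition}

By Lemmas \ref{derived} and \ref{generic} this makes sense, and
\[
x^j\in x^{j+1}\in P^{(j+1)},\qquad b(x^{j+1})<b(x^j).
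\]
In particular the derived sequence is finite.

For example, let $P=\om_1\times\om_1$, let the models be countable, and
suppose that $x=(\xi,\eta)$ with $0<b(\xi)<b(\eta)$. Then $x^1$ is the
strip $(\xi+1)\times\om_1$, and $x^2$ is the $\sigma$-ideal of $P'$
generated by all such strips. The sequence stops there, and the ordinals
$b(x^0)=b(\eta)$ and $b(x^1)=b(\xi)$ recover the two coordinates of $x$
up to a countable error. We will see that derived sequences supply
coordinates in every wpo.

\section{Every wpo is a countable union of bpo's}\label{sect:main}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{dickson} it suffices to obtain (1). For this it is enough
to partition $P$ into countably many sets, each with a quasi-embedding
into some finite power of $\kappa$. Indeed $\kappa^{\times m}$ embeds
into $\kappa^{\times n}$ when $m\leq n$, so such sets can be given
distinct and sufficiently large indices.

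We argue by induction on $\kappa$, for all wpo's at once. When
$\kappa=\aleph_0$ we use singletons. Let $\kappa$ be uncountable and,
assuming as we may that $P$ is nonempty, write
$P=\set{p_\alpha}{\alpha<\kappa}$. Fix Skolem functions for $H_\theta$,
and let $M_\alpha$ be the Skolem hull of
$\{P\}\cup\set{p_\beta}{\beta<\alpha}$. Then $(M_\alpha)_{\alpha<\kappa}$
is a filtration for $P$. Let $\mu_\alpha=|M_\alpha|$, and let
$\delta_\alpha$ be the ordinal sum $\sum_{\beta<\alpha}\mu_\beta$. Since
$\mu_\beta\leq|\alpha|+\aleph_0<\kappa$ for all $\beta\leq\alpha$, we
have
\[
\delta_\alpha+\mu_\alpha=\delta_{\alpha+1}<\kappa.
\]

For $j\in\N$ and $\alpha<\kappa$ let
\[
B_{j,\alpha}=\set{z\in P^{(j)}\cap M_\alpha}{b(z)=\alpha}.
\]
By Lemma \ref{derived} this is a wpo, and it has at most $\mu_\alpha$
elements. The induction hypothesis gives a partition of $B_{j,\alpha}$
into sets $B_{j,\alpha,n}$, $n\geq1$, and quasi-embeddings
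$f_{j,\alpha,n}:B_{j,\alpha,n}\to\mu_\alpha^{\times n}$. For
$z\in B_{j,\alpha,n}$ let $n_j(z)=n$, and let
$g_j(z)\in\kappa^{\times n}$ be obtained from $f_{j,\alpha,n}(z)$ by
replacing each coordinate $\xi$ with $\delta_\alpha+\xi$. All
coordinates of $g_j(z)$ lie in $[\delta_\alpha,\delta_{\alpha+1})$.
Consequently
\begin{equation}\tag{*}\label{star}
\begin{gathered}
\text{if $n_j(u)=n_j(v)$ and $g_j(u)\leq g_j(v)$, then}\\
\text{either $b(u)<b(v)$, or $b(u)=b(v)$ and $u\leq v$ in $P^{(j)}$.}
\end{gathered}
\end{equation}

To $x\in P$ with derived sequence $x^0,\dots,x^k$ we assign the color
\[
c(x)=\langle n_0(x^0),\dots,n_k(x^k)\rangle
\]
and the concatenation $g(x)$ of the tuples $g_0(x^0),\dots,g_k(x^k)$.
There are countably many colors, and the length of $g(x)$ depends only
on $c(x)$. We claim that $g$ is a quasi-embedding on each color class.

Suppose that $c(y)=c(x)$ and $g(y)\leq g(x)$. The derived sequences of
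$y$ and $x$ have the same length $k+1$, and (\ref{star}) applies to
$y^j$ and $x^j$ for every $j\leq k$. We show that $y^j\leq x^j$ in
$P^{(j)}$ by downward induction on $j$.

If $b(y^j)=b(x^j)$ the conclusion is given by (\ref{star}). This covers
$j=k$, where both ordinals are $0$. Otherwise $j<k$ and
$b(y^j)<b(x^j)=\alpha+1$ for some $\alpha$, so that $y^j\in M_\alpha$.
The order of $P^{(j+1)}$ is inclusion, so by the induction on $j$
\[
y^j\in y^{j+1}\subseteq x^{j+1}=I_{M_\alpha}(x^j).
\]
Lemma \ref{generic}(1) now yields $y^j\leq x^j$.

Taking $j=0$ we get $y\leq x$, which proves the claim and the Theorem.
\end{proof}

When $P$ is an ordinal, clause (3) is Theorem \ref{MR}. The dimensions
$n$ cannot be bounded in general, even for a fixed $P$. Indeed, for
regular uncountable $\kappa$ the ordinal $\kappa^{n+1}$ is not a
countable union of sets of smaller order type, and $\kappa^\om$ contains
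all these ordinals.

\section{Indiscernible orders are sufficient and
necessary}\label{sect:indisc}

A quasi-embedding guarantees certain comparabilities, but there may be
others. To describe the order of the pieces exactly we look at initial
segments of $\kappa^{\times n}$. A \emph{box} is a set of the form
$\prod_{i<n}[0,\alpha_i)$ with $0<\alpha_i\leq\kappa$. We call
$(\alpha_i)_{i<n}$ its \emph{bound}.

\begin{lemma}\label{boxes}
Every initial segment of $\kappa^{\times n}$ is a finite union of boxes.
One finite union of boxes is included in another if and only if each
bound from the first is coordinatewise below or equal to some bound from
the second.
\end{lemma}
\begin{proof}
If the complement of the initial segment $D$ is the upward closure of
the finite set $F$, then
\[
D=\bigcap_{a\in F}\ \bigcup_{i<n}\ \set{z}{z_i<a_i}.
\]
Distributing the intersection over the unions, and discarding empty
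terms, gives the first statement. For the second, note that a box is
directed. So if it is covered by finitely many initial segments, it is
contained in one of them.
\end{proof}

\begin{theorem}\label{embed}
Every wpo of cardinality at most $\kappa$, where $\kappa$ is infinite,
is a countable union of sets each of which embeds into an indiscernible
order on some $[\kappa]^k$.
\end{theorem}
\begin{proof}
By Theorem \ref{main} we may assume that the wpo $P$ has a
quasi-embedding $f$ into $\kappa^{\times n}$. For $x\in P$ let $D_x$ be
the initial segment of $\kappa^{\times n}$ generated by
$\set{f(z)}{z\leq x}$. If $y\leq x$ then $D_y\subseteq D_x$. Conversely,
if $D_y\subseteq D_x$ then $f(y)\leq f(z)$ for some $z\leq x$, and so
$y\leq z\leq x$.

Write $D_x$ as a finite union of boxes, none contained in another. Take
their bounds as the rows of a matrix $m(x)$. The \emph{shape} of such a
matrix consists of its dimensions, the positions of the entries equal to
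$\kappa$, and the relations $<$ and $=$ among its entries. There are
countably many shapes, so it suffices to deal with the set $A$ of those
$x$ for which $m(x)$ has a given shape.

Let $k$ be the number of distinct entries below $\kappa$ in this shape.
For each $s\in[\kappa]^k$ there is exactly one matrix $m_s$ of the given
shape whose entries below $\kappa$ are the terms of $s$. Define
\[
s\preceq t\iff\text{every row of $m_s$ is coordinatewise $\leq$ some row of $m_t$.}
\]
This relation is reflexive and transitive, and depends only on the
pattern of $(s,t)$. If $s\leq t$ coordinatewise then $m_s\leq m_t$ entry
by entry, so $s\preceq t$. Finally, the rows of each $m_s$ are pairwise
incomparable. Hence $s\preceq t\preceq s$ implies that $m_s$ and $m_t$
have the same set of rows, and so $s=t$. Thus $\preceq$ is an
indiscernible order. By Lemma \ref{boxes}, sending $x$ to the $s$ with
$m_s=m(x)$ embeds $A$ into it.
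\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
Theorem \ref{embed} shows that (2) implies (1).

Assume (1), and let $E$ be an indiscernible order on $[\lambda]^k$. For
any $\nu\geq\lambda$, the patterns that define $E$ also define a
relation $E_\nu$ on $[\nu]^k$. Every configuration of three tuples
already occurs in $[\lambda]^k$, because $\lambda$ is infinite. Hence
$E_\nu$ is a partial order containing the coordinatewise order, and in
particular a wpo. By the Erd\H os--Rado theorem (\cite{ER}) we can
choose $\nu$ so that every coloring of $[\nu]^k$ with countably many
colors has a homogeneous set of order type $\lambda$. Cover $E_\nu$ by
countably many members of $\CC$. One of them contains all increasing
$k$-tuples from a set of order type $\lambda$, and these form a copy of
$E$. As $\CC$ is hereditary, $E\in\CC$.
\end{proof}

The relations between different pieces can be described by patterns as
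well.

\begin{corollary}\label{global}
For every wpo $P$ of infinite cardinality $\kappa$ there are a coloring
$c:P\to\N$ and an assignment of finite increasing tuples $t(x)$ from
$\kappa$ to the elements of $P$ such that the truth of $y\leq x$ depends
only on $c(y)$, $c(x)$ and the pattern of $(t(y),t(x))$.
\end{corollary}
\begin{proof}
Take the sets $P_n$ and quasi-embeddings $f_n$ of Theorem \ref{main}.
Let $x\in P_n$ and $m\leq n$. The sets $\set{y\in P_m}{y\leq x}$ and
$\set{y\in P_m}{x\nleq y}$ are initial segments of $P_m$. Since $f_m$ is
a quasi-embedding, each of them is the preimage under $f_m$ of the
initial segment generated by its image. Write these $2n$ initial
segments as finite unions of boxes.

Let $t(x)$ list the ordinals below $\kappa$ which occur in $f_n(x)$ or
in the bounds of these boxes. Let $c(x)$ code $n$ and the way in which
$f_n(x)$ and the bounds are assembled from $t(x)$ and $\kappa$. If
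$y\in P_m$, $x\in P_n$ and $m\leq n$, then the two colors and the
pattern tell us which boxes of $x$ contain $f_m(y)$. They therefore
decide both $y\leq x$ and $x\leq y$.
\end{proof}

\section{Basic orders classify wpo's of successor
cardinality}\label{sect:basic}

The indiscernible orders of Theorem \ref{embed} may be much more
complicated than the wpo we started with. In this section we show that
for wpo's of cardinality $\mu^+$, and decompositions into $\mu$ pieces,
suitable target orders can be found inside the wpo itself. The infinite
cardinal $\mu$ is fixed throughout.

\begin{definition}
Let $T\subseteq[\mu^+]^k$. A \emph{node} of $T$ is an initial segment
$s\rst i$, $i\leq k$, of some $s\in T$. A \emph{child} of a node is a
node extending it by one term. We say that $T$ is \emph{tree-like} if,
for $s,t\in T$, $s_i=t_j$ implies $s\rst i=t\rst j$ (and hence $i=j$). A
tree-like set is \emph{full} if it is nonempty and every node of length
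less than $k$ has $\mu^+$ children.

A \emph{$\mu^+$-basic order} is a wpo whose domain is a full tree-like
set, and in which the truth of $s\leq t$ depends only on the pattern of
$(s,t)$.
\end{definition}

For every $k$ there is a full tree-like set all of whose terms are
successor ordinals. To get one, choose pairwise disjoint unbounded sets
$X_u\subseteq\mu^+$ of successor ordinals, indexed by the finite
increasing tuples $u$. Then take those $s\in[\mu^+]^k$ such that
$s_i\in X_{s\rst i}$ for all $i<k$. The case $k=0$ shows that the one
point order is basic.

\begin{lemma}\label{full}
Let $T\subseteq[\mu^+]^k$ be a full tree-like set.
\begin{enumerate}
  \item Every tree-like $S\subseteq[\mu^+]^k$ has a map into $T$ which
      preserves the patterns of pairs.
  \item If $T$ is covered by at most $\mu$ sets, one of them has a full
      subset.
\end{enumerate}
\end{lemma}
\begin{proof}
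(1) Map the empty node to itself. A nonempty node of $S$ is determined
by its last term. Go through these nodes in increasing order of last
terms, so that each has at most $\mu$ predecessors and comes after its
parent. Map each node to a child of the image of its parent whose last
term exceeds the last terms of all the images chosen so far. This is
possible because $T$ is full. The induced map on terms is strictly
increasing, and so patterns are preserved.

(2) Color each element of $T$ by a set of the cover which contains it.
Working down from length $k$, give each shorter node a color shared by
$\mu^+$ of its children. The elements of $T$ all of whose initial
segments have the color of the empty node form a full set.
\end{proof}

By (1), basic orders defined by the same patterns embed into each other.
So there are countably many basic orders up to mutual embeddability.

To compare two points exactly we unfold their derived sequences, using a
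universal quantifier for the point on the left and an existential one
for the point on the right.

\begin{definition}
Let $w$ be a word with $i$ occurrences of $\forall$ and $j$ occurrences
of $\exists$. We define a relation $\leq_w$ between $P^{(i)}$ and
$P^{(j)}$ by recursion on $w$. For the empty word it is the order of
$P$, and
\begin{align*}
u\leq_{\forall w}v&\iff u'\leq_w v\text{ for all }u'\in u,\\
u\leq_{\exists w}v&\iff u\leq_w v'\text{ for some }v'\in v.
\end{align*}
The \emph{diagonal} $d(z)$ of $z\in P^{(i)}$ is the set of words $w$
with $i$ occurrences of each letter such that $z\leq_w z$.
\end{definition}

An immediate induction on $w$ shows that $u\leq_w v$ is preserved when
$u$ decreases in $P^{(i)}$ or $v$ increases in $P^{(j)}$.

\begin{lemma}\label{unfold}
Fix a filtration for the wpo $P$, and let $y^i$ and $x^j$ be terms of
the derived sequences of $y$ and $x$. Suppose that the ordinals
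\[
b(y^0),\dots,b(y^{i-1}),\quad b(x^0),\dots,b(x^{j-1})
\]
are distinct, and are all greater than both $b(y^i)$ and $b(x^j)$. List
them in increasing order, and form the word $w$ by writing $\forall$ for
those coming from $y$ and $\exists$ for those coming from $x$. Then
$y\leq x$ if and only if $y^i\leq_w x^j$.
\end{lemma}
\begin{proof}
We use induction on $i+j$. There is nothing to prove when $w$ is empty.

Suppose $w=\forall w'$. The least ordinal in the list is then
$b(y^{i-1})=\alpha+1$, and $x^j\in M_\alpha$. By the induction
hypothesis, $y\leq x$ if and only if $y^{i-1}$ belongs to
\[
D=\set{u\in P^{(i-1)}}{u\leq_{w'}x^j}.
\]
This set is an initial segment and belongs to $M_\alpha$. So it contains
$y^{i-1}$ if and only if it includes $I_{M_\alpha}(y^{i-1})=y^i$. The
latter says that $y^i\leq_w x^j$.

Suppose $w=\exists w'$. Now the least ordinal is $b(x^{j-1})=\alpha+1$,
and $y^i\in M_\alpha$. By the induction hypothesis, $y\nleq x$ if and
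only if $x^{j-1}$ belongs to
\[
D=\set{v\in P^{(j-1)}}{y^i\nleq_{w'}v}.
\]
Again $D$ is an initial segment in $M_\alpha$. So $x^{j-1}\in D$ if and
only if $x^j\subseteq D$, which says that $y^i\nleq_w x^j$.
\end{proof}

\begin{theorem}\label{inner}
Every wpo $P$ of cardinality at most $\mu^+$ is a union of at most $\mu$
sets, each of which embeds into a $\mu^+$-basic suborder of $P$ (that
is, a suborder isomorphic to a $\mu^+$-basic order).
\end{theorem}
\begin{proof}
Choose a filtration $(M_\alpha)_{\alpha<\mu^+}$ for $P$ such that
$\mu+1\subseteq M_0$, $|M_\alpha|=\mu$ and $M_\alpha\in M_{\alpha+1}$
for all $\alpha$. Call $A\subseteq P$ \emph{uniform of type}
$\langle d_0,\dots,d_k\rangle$ if:
\begin{itemize}
  \item every $x\in A$ has a derived sequence $x^0,\dots,x^k$ of length
      $k+1$, and $d(x^i)=d_i$ for all $i\leq k$;
  \item if $x,y\in A$ and $b(y^i)=b(x^j)$, then $i=j$ and $y^i=x^i$.
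\end{itemize}
For $x$ in such a set let
\[
t(x)=\langle b(x^{k-1}),\dots,b(x^0)\rangle\in[\mu^+]^k.
\]
Since $b(y^k)=b(x^k)=0$, all elements of $A$ have the same last term
$x^k$. Moreover, once two derived sequences agree they continue to
agree. It follows that $t$ is one-to-one on $A$ and that its range is
tree-like.

Given $x,y\in A$, let $i$ be least with $y^i=x^i$. Then $t(y)$ and
$t(x)$ share their first $k-i$ terms, and their remaining $2i$ terms are
distinct. Lemma \ref{unfold} applies with $j=i$, and shows that
$y\leq x$ if and only if the corresponding word $w$ belongs to $d_i$.
Both $i$ and $w$ can be read off the pattern of $(t(y),t(x))$. Therefore
\begin{equation}\tag{**}\label{rule}
\begin{gathered}
\text{in a uniform set, the truth of $y\leq x$ depends only}\\
\text{on the type of the set and the pattern of $(t(y),t(x))$.}
\end{gathered}
\end{equation}\smallskip

We first show that $P$ is a union of at most $\mu$ uniform sets. Fix
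one-to-one maps $e_\alpha:M_\alpha\to\mu$, and a one-to-one map $r$ from
$\mu^+$ into the product space $2^\mu$. This space has a base of $\mu$
open sets. For $x\in P$ with derived sequence $x^0,\dots,x^k$, choose
pairwise disjoint basic open sets $U_0,\dots,U_k$ with
$r(b(x^i))\in U_i$. Color $x$ by the sequence of triples
\[
\big(d(x^i),\ e_{b(x^i)}(x^i),\ U_i\big),\qquad i\leq k.
\]
There are at most $\mu$ colors. Suppose $y$ and $x$ have the same color
and $b(y^i)=b(x^j)$. Then $U_i$ meets $U_j$, so $i=j$, and the second
components give $y^i=x^i$. Thus each color class is uniform.\smallskip

Now let $A$ be a nonempty uniform set of type
$\langle d_0,\dots,d_k\rangle$. We construct a uniform set
$B\subseteq P$ of the same type such that the range of $t$ on $B$ is
full. This will finish the proof. Indeed, by (\ref{rule}) $B$ is then
isomorphic to a basic order, and by (\ref{rule}) and Lemma
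\ref{full}(1) $A$ embeds into $B$.

Let $L_0=\set{z\in P}{d(z)=d_0}$. For $i<k$ let $L_{i+1}$ be the set of
all $I\in P^{(i+1)}$ such that $d(I)=d_{i+1}$, $I$ has no maximum, and
every subset of $I$ of cardinality at most $\mu$ has an upper bound in
$I\cap L_i$. All the $L_i$ belong to $M_0$.

Fix $x\in A$. We claim that $x^i\in L_i$ for all $i\leq k$. This is
clear for $i=0$. Assume it for some $i<k$, and let $b(x^i)=\alpha+1$.
Then $I=x^{i+1}$ has the right diagonal, and it has no maximum by Lemma
\ref{generic}(3). Suppose some subset of $I$ of cardinality at most
$\mu$ had no upper bound in $I\cap L_i$. By elementarity there would be
such a subset in $M_\alpha$, and it would be included in $M_\alpha$. But
by Lemma \ref{generic}(1) $x^i\in I\cap L_i$ would be an upper bound for
it. This proves the claim.

Let $T\subseteq[\mu^+]^k$ be a full tree-like set of tuples of successor
ordinals. To each node $u$ of $T$, of length $l$, we attach an element
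$z_u\in L_{k-l}$ such that $b(z_u)$ is the last term of $u$, or $0$ if
$u$ is empty. To the empty node we attach $x^k$. Let $u$ be a node of
length $l>0$ with last term $\alpha+1$, and let $I$ be the element
attached to its parent. Then $I\in L_{k-l+1}\cap M_\alpha$. The set
$I\cap M_\alpha$ has cardinality at most $\mu$ and belongs to
$M_{\alpha+1}$. By the definition of $L_{k-l+1}$ and elementarity, it
has an upper bound
\[
z_u\in I\cap L_{k-l}\cap M_{\alpha+1}.
\]
Lemma \ref{generic}(4) gives $I_{M_\alpha}(z_u)=I$. As $I$ has no
maximum, Lemma \ref{generic}(3) gives $z_u\notin M_\alpha$. Hence
$b(z_u)=\alpha+1$.

Let $B=\set{z_s}{s\in T}$. By construction the derived sequence of $z_s$
is $z_{s\rst k},\dots,z_{s\rst 0}$. So its diagonals are
$d_0,\dots,d_k$, and $t(z_s)=s$. Since $T$ is tree-like, distinct nodes
$u$ have distinct values $b(z_u)$. Thus $B$ is uniform of the required
type, and the range of $t$ on $B$ is $T$.
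\end{proof}

\begin{proof}[Proof of Theorem \ref{basic}]
Theorem \ref{inner} shows that (2) implies (1). Conversely, assume (1)
and let $E$ be a basic order which embeds into $P$. Then $E$ is covered
by at most $\mu$ members of $\CC$. By Lemma \ref{full}(2) one of them
has a full subset, and by Lemma \ref{full}(1) $E$ embeds into that
subset. Hence $E\in\CC$.
\end{proof}

Taking $\mu=\aleph_0$, and letting $\CC$ be the class of orders
embeddable into $Q$, we obtain the classification announced in the
introduction.

\begin{corollary}\label{invariant}
Let $P$ and $Q$ be wpo's of cardinality at most $\aleph_1$. Then $P$ is
a countable union of sets embeddable into $Q$ if and only if every
$\om_1$-basic order which embeds into $P$ also embeds into $Q$.
\end{corollary}

We do not have an analogous classification, up to countable
decomposition, of the wpo's of cardinality greater than $\aleph_1$.

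\section{Partial orders without infinite antichains
decompose}\label{sect:FAC}

The \emph{lexicographic sum} of partial orders $P_i$ along a partial
order $I$ consists of the pairs $(i,x)$ with $x\in P_i$, where
$(i,x)\leq(i',x')$ if either $i<i'$, or $i=i'$ and $x\leq x'$. When all
the $P_i$ are equal to $Q$ it is the \emph{lexicographic product} of $I$
and $Q$. An \emph{augmentation} of a partial order is a partial order on
the same set with at least the same comparabilities. We use the
following theorem of Abraham, Bonnet, Cummings, D\v zamonja and Thompson
(\cite{ABCDT}).

\begin{theorem}\label{ABCDT}
Let $\mathcal B$ consist of the wpo's, the duals of wpo's, and the linear
orders. The partial orders without infinite antichains form the least
class which includes $\mathcal B$ and is closed under augmentations and
under lexicographic sums along members of $\mathcal B$.
\end{theorem}

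This description involves arbitrary wpo's and a transfinite iteration.
After a countable partition both can be dispensed with.

\begin{definition}
A \emph{Dickson product} is a lexicographic product of finitely many
factors, each of which is a linear order, an order $\lambda^{\times n}$
with $\lambda$ an ordinal, or the dual of such an order. Its
\emph{format} lists the kinds of the factors and their exponents $n$.
\end{definition}

Dickson products have no infinite antichains. So the next result
characterizes the countable unions of partial orders without infinite
antichains, and can be read as a form of Dilworth's theorem for them.

\begin{theorem}\label{FAC}
Every partial order without infinite antichains is a countable union of
sets each of which has a quasi-embedding into a Dickson product.
\end{theorem}
\begin{proof}
Let $\KK$ be the class of partial orders which have such a
decomposition. By Theorem \ref{main} it includes $\mathcal B$. It is
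closed under augmentations, because a quasi-embedding remains one when
comparabilities are added to its domain. By Theorem \ref{ABCDT} it
suffices to show that $\KK$ is closed under lexicographic sums.

Let $I$ and all the $P_i$, $i\in I$, belong to $\KK$, and fix
decompositions of them with pieces indexed by $\N$. Color $(i,x)$ by the
index of a piece of $I$ containing $i$, the index of a piece of $P_i$
containing $x$, and the format of the Dickson product associated with
the latter piece. There are countably many colors.

Fix a color. Any set of Dickson products of a single format embed into a
common one: take large enough ordinals, and for each linear factor take
a sum of the linear orders which occur in that position. So we have a
quasi-embedding $f$ of the relevant piece of $I$ into a Dickson product
$D$, and quasi-embeddings $g_i$ of the relevant pieces of the $P_i$ into
a single Dickson product $D'$. Map $(i,x)$ to $(f(i),g_i(x))$ in the
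lexicographic product of $D$ and $D'$, which is again a Dickson product.
If $f(i)<f(i')$ then $i<i'$. If $f(i)=f(i')$ and
$g_i(x)\leq g_{i'}(x')$, then $i=i'$ and $x\leq x'$. Hence this map is a
quasi-embedding of the color class.
\end{proof}

\end{document}
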